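\documentclass{article}
\usepackage{amsmath,amssymb,latexsym,theorem}
\numberwithin{equation}{section}
\theoremstyle{break}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\qd}{\hspace*{\fill}$\Box$\\}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\zz}{{\mathfrak z}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\La}{\Lambda}

\begin{document}

\begin{center}
{\Large\bf Automorphic products of singular weight\\[2mm] in large dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{1.5cm}

\noindent
We classify the holomorphic automorphic products of singular weight on $O_{l,2}$ for $l\geq 11$, with no assumption on the lattice, the level or the character. There are five, and all are twisted denominator functions of the fake monster algebra. The bound is sharp: for $l=10$ we construct a product that does not arise in this way. For $l\geq 9$ the denominator function of the fake monster superalgebra is the only product of singular weight that has no real roots at some cusp.

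\section{Introduction}

The denominator functions of the fake monster algebra (\cite{B1}) and the fake monster superalgebra (\cite{S1}) are holomorphic automorphic products of the singular weight $l/2-1$ on $O_{l,2}$, with $l=26$ and $l=10$. Every element $g$ of Conway's group $Co_0$ with nontrivial fixed lattice twists the first of them into another such product $\Phi_g$ (\cite{B2}, \cite{S2}, \cite{WW2}). Functions of this kind are expected to single out the generalized Kac-Moody superalgebras with natural constructions, and Borcherds asked for their classification (\cite{B3}, section 17, and \cite{B4}, Problem 16.2). We solve this problem for $l\geq 11$. The products are the $\Phi_g$ with the Frame shapes
\[ 1^{24},\quad 1^82^8,\quad 1^63^6,\quad 2^{12},\quad 1^42^24^4 . \]
For $l=9$ there are none. For $l=10$ there are five possible shapes, and four of them determine the product. The fifth, $2^44^4$, does not. It also belongs to a new product, which we build from two copies of the denominator function of the fake monster superalgebra. We do not determine how many products have this last shape, and we do not classify the products with $l\leq 8$.

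The earlier classifications restrict the lattice. Under various further hypotheses, lattices of prime or squarefree level are treated in \cite{S3}, \cite{S4}, \cite{D} and \cite{WW2}, and regular lattices in \cite{DSW}. The strongest result is due to Sun, Wang and Williams (\cite{SWW}), who find the 27 products on lattices that split two unimodular hyperbolic planes. For arbitrary lattices Wang and Williams (\cite{WW1}) have shown that the products are reflective and have settled the range $l\geq 21$. Their reflectivity theorem is our starting point.

The proof goes as follows. A form $F$ of singular weight is nonzero on some 1 dimensional cusp. Its boundary value $f$ has no zeros in the upper half plane, and the Weyl group forces it to have at most simple zeros at the cusps. For $l\geq 9$ this leaves ten eta quotients. The next Fourier-Jacobi coefficient is a theta function. At each zero of $f$ it is supported on a set of simple roots, and these sets are related by Fourier transforms. If equality holds in the uncertainty principle the sets are lattices, from which we recover $F$. For seven of the ten forms the integrality of the Cartan numbers forces equality. For $2^{12}$ and $3^8$ we reduce the roots modulo $2$ or $3$ and use the classification of finite reflection groups to find a cusp where it holds.

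The description of simple roots by balls in Euclidean space is Conway's (\cite{CS}, chapter 27). Cusps on which $F$ does not vanish are used in \cite{WW2} and \cite{DSW}, and for the lattices considered there much of Proposition \ref{weyl} is in \cite{SWW}.

The paper has five further sections. Section 2 describes the expansion of $F$ at a 0 dimensional cusp and section 3 the expansion at a 1 dimensional cusp. In section 4 we list the boundary values. In section 5 we show that nine of them determine $F$. The last section contains the new product and the main theorems.

\section{Singular products}

In this section we fix the notation and show that the Fourier expansions of a singular product look like denominator formulas.

\subsection{Roots}

Let $V$ be a rational quadratic space of signature $(l,2)$ with $l\geq 3$. Put $k=l/2-1$ and $e(t)=\exp(2\pi it)$. A {\em singular product} is a nonzero holomorphic modular form $F$ of weight $k$ for an arithmetic subgroup $\Gamma$ of $O(V)$, with a multiplier system of finite order, whose zeros lie on rational quadratic divisors. This includes the holomorphic Borcherds products of weight $k$ on all lattices in $V$.

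A {\em root} of $F$ is a vector $r\in V\otimes\R$ with $r^2=2$ such that $r^\perp$ is one of these divisors. By \cite{WW1}, Theorem 1.2 and Lemma 3.1, the zeros of $F$ are simple, $F$ changes sign under the reflections $\sigma_r$, and these generate an arithmetic group together with $\Gamma$. So we assume that they lie in $\Gamma$. By the Koecher principle the roots determine $F$ up to a constant. Two singular products are {\em equivalent} if an isometry of the real spaces maps the roots of one onto the roots of the other. Such an isometry is a multiple of a rational similarity.

A root $r'$ has {\em class} $d$ relative to $r$ if $d$ is squarefree and $r$ and $\sqrt d\,r'$ lie in the same real multiple of $V$. The trace of $\sigma_r\sigma_{r'}$ is an integer, so that
\begin{equation}\label{int} (r,r')\in\sqrt d\,\Z . \end{equation}

\subsection{Weyl chambers}

Let $z\in V$ be isotropic. On the tube domain in $(z^\perp/z)\otimes{\mathbb C}$ we have
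\[ F=\sum a(\lambda)e^\lambda,\qquad e^\lambda=e(-(\lambda,Z)). \]
Since the weight is singular, the exponents, i.e. the $\lambda$ with $a(\lambda)\neq 0$, are isotropic vectors in the closed positive cone. The roots orthogonal to $z$ give affine mirrors in the tube domain. The mirrors parallel to a given one form a discrete periodic set that is closed under reflections. Hence they are the zeros of a function $1-\zeta e^\al$ with $|\zeta|=1$. We call $\al$ a {\em normalized root} and put $\al^\vee=2\al/\al^2$. Let $W$ be the group generated by the linear reflections $\sigma_\al$. We choose a chamber $C$ of $W$ and take the simple roots $\al$ with $(\al,C)<0$.

\begin{prop}\label{weyl}
If no root is orthogonal to $z$ then $a(0)\neq 0$. Otherwise there is an isotropic vector $\rho\neq 0$ with the following properties.
\begin{enumerate}
\item $(\rho,\al)=-\al^2/2$ for all simple roots $\al$.
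\item $\rho$ is an exponent, and each exponent is of the form $w(j\rho)$ with a unique $w\in W$ and a unique positive integer $j$.
\item $(\bt,\al^\vee)\in\Z$ for all normalized roots $\al,\bt$.
\item The only rational isotropic vectors that have negative product with all simple roots are the positive multiples of $\rho$.
\end{enumerate}
\end{prop}
\pf If there are no roots let $C$ be the positive cone. Put $Y=\mbox{Im}\,Z$. The zeros coming from roots with $(r,z)\neq 0$ satisfy $-Y^2\leq b$ for a constant $b$. So on the tube over the convex set $\{Y\in C\,|\,-Y^2>b\}$ we can write $F=e^\rho\exp(h)$ with $h$ periodic. Along rays in $C$ the function $F$ is bounded, so that $\mbox{Re}\,h$ is bounded above by a linear function. Therefore the exponents $\mu$ of $h$ satisfy $(\mu,C)\leq 0$. It follows that $\rho$ is an exponent of $F$ and that $(\lambda-\rho,C)\leq 0$ for all exponents $\lambda$.

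Near a generic point of the wall $\al^\perp$ the quotient $F/(1-\zeta e^\al)$ has no zeros. So the vector belonging to the neighbouring chamber is $\rho+\al$. It is also $\sigma_\al\rho$. This gives 1, and shows that $\rho$ lies in $\overline C$ and is orthogonal to no root.

Suppose $\rho\neq 0$. Each exponent is conjugate to an exponent $\lambda\in\overline C$. In $0=(\lambda,\rho)+(\lambda,\lambda-\rho)$ neither term is positive. Hence $\lambda=j\rho$ with $j\geq 1$. If there were no roots the stabilizer of $z$ in $\Gamma$ would fix the line through $\rho$, which is impossible. The translation by $\al^\vee$ is a product of two reflections and so fixes $F$. This gives $j\in\Z$ and 3. Finally the stabilizer of a vector as in 4 preserves $C$ and hence $\rho$. It contains unipotent elements, and these fix only one isotropic line. \qd

In particular $F$ is determined by the numbers $a(j\rho)$ and the mirrors of the simple roots.

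\section{Leech planes}

In this section we study the first two Fourier-Jacobi coefficients of $F$ at a cusp where $F$ does not vanish.

\subsection{Simple roots}

A {\em Leech plane} is an isotropic plane $I\subset V$ such that $F$ is not identically zero on the corresponding 1 dimensional cusp. By Proposition \ref{weyl} every isotropic vector lies in a Leech plane, and no root is orthogonal to a Leech plane.

We fix a Leech plane $I$ and write the vectors of $V\otimes\R$ as $(v,x,a)$, where $v,a\in\R^2$ and $x$ lies in a Euclidean space $E$ of dimension $2k$, in such a way that $I\otimes\R=\{(0,0,a)\}$ and
\[ \big((v,x,a),(v',x',a')\big)=(x,x')-\det(v,a')-\det(v',a). \]
The components of a vector $y$ are denoted by $v(y)$ and $x(y)$. The points of the domain are ${\cal Z}=((\tau,1),-\zz,(\tau\sigma-\zz^2/2,\sigma))$. For $y=((m,0),x,(t,n))$ we have $-(y,{\cal Z})=n\tau+(x,\zz)+m\sigma-t$. We are free to change the coordinates by $SL_2(\R)$, which acts on $v$ and $a$, and by the real Heisenberg group of $I$. The latter adds to $x$ an arbitrary linear function of $v$, and its centre adds to $a$ a multiple of $v$. We can also rescale $\sigma$. We do this so that
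\[ F=f(\tau)+\varphi(\tau,\zz)\,e(\sigma)+\ldots \]
where $\varphi\neq 0$ is the first nonzero coefficient after $f$. Put $q=e(\tau)$.

Let $U$ be the set of vectors $A(1,0)$, $A\in SL_2(\R)$, for which the leading term of $f|A$ is a multiple of $q$. Each cusp at which $f$ vanishes contributes one pair $\pm u$. For $u\in U$ let $X_u$ be the set of roots with $v(r)=u$.

Suppose that $u=(1,0)\in U$ and apply Proposition \ref{weyl} to $z=(0,0,u)$. We can choose the chamber so that $e^\rho=q$. The {\em level} of an exponent or normalized root $\lambda$ is $-(\rho,\lambda)$. A simple root of level $m$ is represented by vectors
\[ \bt=\big((m,0),\,my,\,(t,\,my^2/2-1)\big) \]
proportional to roots, where $t$ runs through a class modulo $1$. We call $y$ its {\em centre}. For two simple roots
\begin{equation}\label{dist}
(\bt,\bt')=\frac{mm'}{2}\Big(\frac2m+\frac2{m'}-(y-y')^2\Big).
\end{equation}
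Part 4 of Proposition \ref{weyl} says that the closed balls with centres $y$ and squared radii $2/m$ cover the rational points of $E$.

\begin{prop}\label{one}
\begin{enumerate}
\item $f$ has no zeros in the upper half plane. If $A(1,0)\in U$ then $f|A$ is a power series in $q$.
\item Each root satisfies $v(r)=\lambda u$ with $u\in U$ and $\lambda\geq 1$.
\item Let $u=(1,0)\in U$ and $f=cq+\ldots$. Then $X_u$ consists of the representatives of the simple roots of level $1$, and
\[ \varphi=-c\sum_{x\in x(X_u)} e(-t)\,q^{x^2/2}\,e((x,\zz)). \]
The set $x(X_u)$ is periodic and its nonzero differences have even norms $\geq 4$.
\end{enumerate}
\end{prop}
\pf No root is orthogonal to $I$. So for $(\tau,\zz)$ in a compact set $F$ has no zeros with large $\mbox{Im}\,\sigma$, and $f$ has no zeros by Hurwitz's theorem. At a cusp where $f$ vanishes we have $f=\sum a(j\rho)q^j$.

For $w\in W$ the vector $w\rho-\rho$ is a sum of as many positive roots as the length of $w$. A positive normalized root $\bt$ is conjugate to a simple root of level $\bt^2/2$. Its own level is at least $\bt^2/2$, with equality only if it is simple. Hence the least positive level of an exponent, which is $1$, is the least level of a simple root, and the exponents of level $1$ are the vectors $\rho+\al$ with $\al$ simple of level $1$. This gives the formula for $\varphi$. The root proportional to $\bt$ has $v=\lambda u$ with $\lambda\geq(\bt^2/2)^{1/2}\geq 1$, and $\lambda=1$ exactly for the simple roots of level $1$. Every root $r$ is orthogonal to $(0,0,v(r))$, so 2 follows. The last statement follows from (\ref{int}), (\ref{dist}) and the invariance of $F$ under a lattice in the Heisenberg group. \qd

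We write $d_u$ for the density of $x(X_u)$ and $\La_u$ for the even lattice generated by its differences.

\subsection{The Fourier transform}

Let $u,u'\in U$ with $\omega=\det(u,u')>0$. We choose coordinates in which $u=(1,0)$ and $u'=(0,\omega)$. Let $cq$ and $c'q$ be the leading terms of $f$ and $f|J$, and put
\[ J=\begin{pmatrix}0&-1/\omega\\ \omega&0\end{pmatrix},\qquad \kappa=\frac{i^kc'}{\omega^kc}. \]
For a vector $y$ with $v(y)=u'$ let $S(y)$ be the mean value of $e(-(r,y)/\omega)$ over $r\in X_u$, taken over the $x(r)$ in large balls.

\begin{prop}\label{four}
\begin{enumerate}
\item $S(y)=\kappa/d_u$ for $y\in X_{u'}$, and $S(y)\neq 0$ if and only if $x(y)\in x(X_{u'})$.
\item $|c|^2d_u=|c'|^2d_{u'}$. So $|S|=1/\delta$ on $X_{u'}$, where $\delta=\omega^k(d_ud_{u'})^{1/2}\geq 1$.
\item $x(X_u)$ is invariant under translation by $\omega\La_{u'}^*$.
\end{enumerate}
\end{prop}
\pf Poisson summation gives
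\[ \varphi|J=-c\,(\omega/i)^k d_u\sum_{x'}M(x')\,q^{x'^2/2}\,e((x',\zz)) \]
where $M(x')$ is the mean value of $e(-t-(x,x')/\omega)$ over $X_u$. By Proposition \ref{one} this equals $-c'\sum e(-t')q^{x'^2/2}e((x',\zz))$, summed over the roots $r'=(u',x',(-n'/\omega,\omega t'))$ in $X_{u'}$. Since $(r,r')=(x,x')+\omega(t-t')$ we get 1. For 2 we average over $X_u\times X_{u'}$ in the two possible orders. Adding a vector of $\omega\La_{u'}^*$ to $x(r)$ does not change the modulus of the mean over $X_{u'}$. So 3 follows from 1 with the roles of $u$ and $u'$ exchanged. \qd

We call the pair $u,u'$ {\em split} if $\delta=1$, i.e. if $(r,r')$ is constant modulo $\omega$ on $X_u\times X_{u'}$. Then $x(X_u)$ lies in a coset of $\omega\La_{u'}^*$ and is equal to it by 3. For the eta quotients occurring below $\kappa$ is positive. In this case $(r,r')\in\omega\Z$, and we can choose the coordinates so that
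\begin{equation}\label{nf}
X_u=\{((1,0),x,(t,x^2/2-1))\,|\,x\in\La,\ t\in\Z\}
\end{equation}
and $J^{-1}X_{u'}$ is given by the same formula with $\La'=\omega\La^*$. The lattices $\La$ and $\La'$ are even with minimum at least $4$. We have $\varphi(\tau,0)=-c\,\theta_\La(\tau)$ and
\[ \det\La=\omega^{2k}|c/c'|^2. \]

\begin{prop}\label{cand}
Assume (\ref{nf}) with $\omega=p\in\{2,3\}$. Then a simple root of level $m>1$ at $u$ has $m\in\{p,p^2\}$ and $t\in\Z$. Its centre $y$ lies in $\La^*\cap\frac1m\La$, and $(y-x)^2\in 2+2/m+2\Z_{\geq 0}$ for all $x\in\La$.
\end{prop}
\pf For $r'\in X_{u'}$ we have $(\bt,r')=m(y,x')-mpt'+pt$. By (\ref{int}) all these numbers lie in $s\Z$, where $s=\sqrt{md}$ with $d$ squarefree. As $t$ and $t'$ can be changed by integers, $j=p/s$ and $mj$ are integers. Now $m=p^2/j^2d>1$ leaves only $j=1$ and $m\in\{p,p^2\}$. So $(\bt,r')\in p\Z$. Taking $x'=0$ gives $t\in\Z$, and then $my\in\La$. The rest follows from (\ref{dist}) and part 3 of Proposition \ref{weyl}. \qd

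\section{The boundary values}

In this section we determine the possible forms $f$ for $l\geq 9$, i.e. $k\geq 7/2$. For a shape $\prod d^{b_d}$ we put $\eta_{\prod d^{b_d}}=\prod\eta(d\tau)^{b_d}$. A Leech plane has this {\em shape} if $f$ is a multiple of the eta quotient in suitable coordinates. We write $\theta=\sum_{n\in\Z}q^{n^2}$.

\subsection{The group of $f$}

For $r\in X_u$ the element $\sigma_r\sigma_{r+(0,0,u)}$ acts on $v$ by a transvection $T_u$, which becomes $\tau\mapsto\tau\pm1$ if $u=(1,0)$. Let $G_0\subset PSL_2(\R)$ be generated by the $T_u$. It is normal in the stabilizer $G$ of the line ${\mathbb C}f$, which is a Fuchsian group of some finite covolume $2\pi\nu$.

By Proposition \ref{one} the order of $f$ at a cusp of $G$ is either $0$ or $1/d$, where $T_u$ is the $d$-th power of a primitive parabolic element. We fill in each cusp of the second kind as a cone point of order $d$. The resulting orbifold has fundamental group $G/G_0$. The valence formula $\sum 1/d=k\nu/2$ shows that its Euler characteristic is
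\[ \chi=(k/2-1)\,\nu>0. \]
Hence $G/G_0$ is finite. The same construction for $G_0$ gives a simply connected orbifold. This is either a plane, with $\chi=1$, or a sphere with at most two cone points of coprime orders $a,b$, with $\chi=1/a+1/b$. Since $G_0$ preserves a lattice we may assume that it is a subgroup of $PSL_2(\Z)$, of index $\mu=6\nu$. Then
\[ k=2+12\chi/\mu . \]
The form $f^4$ is fixed by the $T_u$ and so has trivial multiplier on $G_0$. Therefore $d$ divides $4$. The index $\mu$ is congruent modulo $2$ to the number of elliptic points of order $2$, and modulo $3$ to the number of those of order $3$. The solutions with $2k\in\Z$ and $k\geq 7/2$ are
\[ \renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|l|c}
k&\mu&\mbox{special points}&G_0\\ \hline
12&1&\mbox{elliptic of orders $2$ and $3$}&\Gamma_0(1)\\
8&3&\mbox{elliptic of order }2&\Gamma_0(2)\\
6&4&\mbox{elliptic of order }3&\Gamma_0(3)\\
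6&6&\mbox{none}&\Gamma_0(4)\\
5&6&\mbox{a cusp with }d=2&\Gamma_0(4)\\
9/2&6&\mbox{a cusp with }d=4&\Gamma_0(4)\\
9/2&4&\mbox{elliptic of order $3$, a cusp with }d=2&\Gamma_0(3)\\
4&6&\mbox{a cusp where $f$ does not vanish}&\Gamma_0(4)\\
4&9&\mbox{elliptic of order }2&\\
4&12&\mbox{none}&*\\
7/2&12&\mbox{a cusp with }d=2&*
\end{array}\]
The groups are given up to conjugation in $PGL_2(\Q)$. A star stands for a torsion free group of genus $0$ and index $12$. Up to conjugation these are $\Gamma(3)$, $\Gamma_1(5)$, $\Gamma_0(6)$ and $\Gamma_0(8)$ (\cite{Be}). For these groups and $\Gamma_0(4)$ the normalizer is transitive on the cusps, so we can move the special cusp to any place we like. In each case $f$ is determined by its divisor.

The case $\mu=9$ does not occur. An element fixing $f$ normalizes $G_0$, so modulo $G_0$ it fixes the elliptic point. Since $f$ has weight $4$ and does not vanish there, the element lies in $G_0$. By the congruence subgroup property for $\mbox{Spin}(V)$ (\cite{Kn}) the form $f$ is fixed by a congruence subgroup. So $G_0$ is a congruence subgroup of genus $0$ and index $9$ with exactly one elliptic point. There is no such group (\cite{CP}).

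\subsection{Level 4 and half-integral weight}

\begin{prop}\label{lev4}
Let $f=\theta^{2k-8}\eta_{1^82^{-8}4^8}$ with $k\in\{4,9/2,5\}$. Then $u=(1,0)$, $u'=(0,2)$ is a split pair and $k\neq 9/2$. For $k=4$ we have $\La\cong E_8(2)$. For $k=5$ the lattice $\La$ is unique up to isometry, and its coordinates can be chosen so that the vectors of odd integral norm in $\La^*\cap\frac12\La$ lie in $\Z^{10}$.
\end{prop}
\pf We have $f|J=i^{-k}f$. If some $(r,r')$ were odd we could make it $1$ by adding a multiple of $(0,0,u)$ to $r$. Then $r-r'$ would be a root with $v=(1,-2)$. This contradicts part 2 of Proposition \ref{one}, because $f$ has order less than $1$ at the cusp $-1/2$. So the pair is split and $\det\La=2^{2k}$.

The form $\theta_\La-\theta^{2k}+4kf$ on $\Gamma_0(4)$ has double zeros at $\infty$ and $0$. Since $k/2<4$ it vanishes. For $k=4$ the same argument applies to $E_8(2)$. So all norms in $\La$ are divisible by $4$ and $\La\cong E_8(2)$.

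Let $k>4$. Then $U$ contains $u''=\lambda(1,2)$, with $\lambda=2$ for $k=9/2$ and $\lambda=\sqrt2$ for $k=5$. At this cusp $\theta_\La/f$ takes the value $-4k$. By Proposition \ref{one} the set $x(X_{u''})$ has at least $4k$ points of norm $2$. Their mutual products are not positive, so they are of the form $\pm\lambda\gamma_i$ with an orthogonal basis $\gamma_i$ of $E$. Proposition \ref{four} for $u,u''$ shows that $e(x^2/4-(x,\gamma_i)/2)$ has nonzero mean value on $\La$. Translating $x$ by $2\La$ and by $4\La^*$ we obtain $\gamma_i\in\La^*$ and $2\gamma_i\in\La$. For $k=9/2$ the vector $2\gamma_i$ has norm $2$, a contradiction.

For $k=5$ the $\gamma_i$ are orthonormal and $2\Z^{10}\subset\La\subset\Z^{10}$. So $\La$ is the preimage of a binary code ${\cal C}$ of dimension $5$, and $\La'$ is the preimage of ${\cal C}^\perp$. Both codes are even of minimum weight at least $4$. The columns of a parity check matrix of ${\cal C}$ are therefore 10 distinct points with sum $0$ in an affine hyperplane of $\F_2^5$. The other 6 points of the hyperplane also have sum $0$, and any five of them are a basis. So ${\cal C}$ is unique. Restriction of linear forms to the 6 points identifies ${\cal C}^\perp$ isometrically with the even code of length 6. Hence ${\cal C}\cap{\cal C}^\perp$ is generated by $(1^{10})$, and the vectors of $\La^*\cap\frac12\La$ outside $\Z^{10}$ have nonintegral norm. \qd

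\begin{prop}\label{shapes}
If $l\geq 9$ then every Leech plane has one of the shapes
\[ 1^{24},\ \ 1^82^8,\ \ 1^63^6,\ \ 1^45^4,\ \ 1^22^23^26^2,\ \ 1^82^{-8}4^8,\ \ 1^42^24^4,\ \ 2^{12},\ \ 3^8,\ \ 2^44^4 . \]
\end{prop}
\pf These are the forms of integral weight in the table. Let $2k$ be odd. For any $u,u'\in U$ the lattice $\omega\La_{u'}^*\subset\La_u$ is even, and its level divides $\omega^2$. As its rank is odd, $4$ divides $\omega^2$. For $\Gamma_0(3)$ the cusps $\infty$ and $0$ give $\omega^2=6$. For $\Gamma(3)$, $\Gamma_1(5)$ and $\Gamma_0(6)$ they give $\omega^2=9,5$ and $6$, if the special cusp is placed elsewhere. The group $\Gamma_0(4)$ is excluded by Proposition \ref{lev4}.

There remains $G_0=\Gamma_0(8)$ and $f=\eta_{2^44^4}/\theta$, with special cusp $1/2$. Take $u=(1,0)$ and $u'=(0,2\sqrt2)$. Then $(r,r')\in\sqrt2\,\Z$. An odd multiple would give a root $r'-\sqrt2\,r$ with $v=\sqrt2(-1,2)$, whereas $2(-1,2)\in U$. So the pair is split. We have $f|J=2^{-1/4}i^{-k}\eta_{2^44^4}(\tau)/\theta(2\tau)$ and $\det\La=2^{11}$. Hence $\theta_\La\theta$ has weight $4$ and trivial character on $\Gamma_0(8)$, and $\psi=\theta_\La/f$ is a function on $X_0(8)$. It has at most simple poles at $\infty$, $0$, $1/4$ and no others, and
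\[ \psi=q^{-1}+2+O(q),\qquad \psi|J=q^{-1}+O(q). \]
The Hauptmodul $h=\eta_{1^42^{-2}4^28^{-4}}+4=q^{-1}+4q+\ldots$ satisfies $h|J=4+32/(h-4)$, and $16/h=\pm q^{-1}+\ldots$ at the cusp $1/4$. It follows that
\[ \psi=h+\frac{32}{h-4}+2-\frac8h . \]
So the coefficient of $q^{-1}$ at $1/4$ has modulus $1/2$. By Proposition \ref{one} this modulus is $0$ or $1$. \qd

\section{Uniqueness}

In this section we show that the first nine shapes determine $F$.

We need the following facts. Let $g\in Co_0$ have a fixed lattice $\La^g$ of rank $2k>0$ in the Leech lattice. Then $\Phi_g$ is a singular product with $l=2k+2$ (\cite{WW2}). The twisted denominator identity (\cite{B2}, section 13) shows that it has a Leech plane whose shape is the Frame shape of $g$. There the centres of level $1$ form the lattice $\La^g$. Furthermore each $g$-orbit of $m$ Leech vectors at mutual squared distance $4$ gives a simple root of level $m$. This is the sum of the corresponding simple roots of $I\!I_{25,1}$, and its centre is the mean of the orbit. Each shape in Proposition \ref{shapes} is the Frame shape of one class of $Co_0$. For $2^{12}$ and $3^8$ the fixed lattices are $D_{12}^+(2)$ and $E_8(3)$ (\cite{Ko}, \cite{HL}).

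\subsection{Squarefree level}

Let $N\in\{1,2,3,5,6\}$ and let $g$ have shape $\prod_{d|N}d^{24/\sigma_1(N)}$. Then $\Phi_g$ is a form on $L_g=I\!I_{1,1}\oplus I\!I_{1,1}(N)\oplus\La^g$, and it vanishes exactly on the hyperplanes $y^\perp$ with $y\in L_g\cap dL_g^*$, $y^2=2d$ and $d|N$ (\cite{S2}, \cite{S3}).

\begin{prop}\label{sqf}
If $F$ has a Leech plane of this shape then $F$ is equivalent to $\Phi_g$.
\end{prop}
\pf The pair $u=(1,0)$, $u'=(0,\sqrt N)$ is split by (\ref{int}). So $\La$ has level dividing $N$ and determinant $N^k$. Define
\[ L=\{(v,x,a)\,|\,v\in\Z\times N\Z,\ x\in\La,\ a\in\Z^2\}\cong I\!I_{1,1}\oplus I\!I_{1,1}(N)\oplus\La . \]
The span of $X_u$ and $\sqrt N X_{u'}$ contains the vectors $(0,0,a)$ with $a=(1,0)$, $a=(0,N)$ and $a=(0,(x,x_1))$ for $x,x_1\in\La$. No prime factor of $N$ divides all the $(x,x_1)$, so the span is $L$. If $(r,r')=\sqrt N$ then $r-\sqrt Nr'$ is a root. Hence $L$ is spanned by roots of class $1$ relative to $X_u$. By symmetry $\sqrt NL^*$ is spanned by roots of class $N$.

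Let $r$ be a root of class $d$ and put $y=\sqrt d\,r$ and $b=d/\gcd(d,N)$. Then (\ref{int}) gives $y\in dL^*$ and $y\in bL$. So $b^2$ divides $y^2/2=d$, and $b=1$. Thus $d|N$ and $y\in L\cap dL^*$.

If $N\neq 6$ the rank, level and determinant of $\La$ fix its genus, by Milgram's formula. For $N=6$ one more sign is needed, that of the mean value of $(-1)^{x^2/2}$ on $\La$. Take $u''=\sqrt3(1,2)$, a root $r''\in X_{u''}$ and $y=\sqrt3\,r''\in L\cap 3L^*$. For $r\in X_u$ we have
\[ e\big(-(r,r'')/2\sqrt3\,\big)=(-1)^{(r,y)}=(-1)^{(r-y)^2/2}=(-1)^{(x(r)-x(y))^2/2}. \]
By Proposition \ref{four} the mean value depends only on $f$ and $\det\La$. All this applies to $\Phi_g$ as well. So $\La$ and $\La^g$ lie in the same genus and $L\cong L_g$ (\cite{N}). Now $\Phi_g/F$ is holomorphic of weight $0$ and hence constant. \qd

\subsection{Existence of split planes}

Let $p\in\{2,3\}$ and $f=\eta(\tau)^{2k}$ with $2k=24/p$. Then $U$ consists of the vectors $\sqrt p\,w$ with $w\in\Z^2$ primitive. We write $w(y)=v(y)/\sqrt p$, $X_w$ for $X_{\sqrt pw}$ and $e_a=(0,0,a/\sqrt p)$. Classes are taken relative to the $X_w$, whose elements all have the same class. The densities $d_u$ are all equal. If $\det(w,w')=1$ then $\omega=p$ and $\kappa>0$, so the mean $S_w$ over $X_w$ has the value $1/\delta$ on $X_{w'}$. The number $\delta=p^kd_u$ depends only on the plane, and we call the plane split if $\delta=1$.

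\begin{prop}\label{mod}
Suppose $\delta>1$. Then the $X_w$ span an even lattice $L=I\!I_{2,2}\oplus D$ of level dividing $p$, and $I\cap L=\{e_a\,|\,a\in\Z^2\}$. Let $\overline L=L/pL^*$, with the nondegenerate quadratic form $y^2/2$ modulo $p$, and let $n=\dim\overline L$.
\begin{enumerate}
\item Every root has class $1$ or $p$. The roots of class $1$ are the vectors of norm $2$ in $L$ whose image lies in a certain subset $\Delta\subset\overline L$.
\item $n$ is even and the image $\Delta_w$ of $X_w$ has $\delta p^{n/2-2}$ elements.
\item $n>k+2$, and $D$ has a vector of norm $2$.
\end{enumerate}
\end{prop}
\pf {\em The lattice.} By (\ref{int}) the span $L$ is even. The group $I\cap L$ contains the $pe_a$ and is contained in $\{e_a\}$. Let $\det(w,w')=1$ and $r'\in X_{w'}$. Since $\delta>1$, no $r\in X_w$ is constant modulo $p$ on $X_{w'}$. So the average of $S_w$ over $r'+(L\cap I^\perp)$ is zero. Each nonzero value occurs at a vector $r''+e$ with $r''\in X_{w'}$ and $e\in I\cap L$, and equals $e(-(X_w,e)/p)/\delta$. Hence some $e\in I\cap L$ has $(X_w,e)\not\equiv 0$ modulo $p$. As this holds for every $w$, all $e_a$ lie in $L$. So $L$ splits as stated, and we adapt the coordinates to the splitting.

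Let $y\in pL^*\cap I^\perp$. Then $S_w(r'+y)=S_w(r')$ whenever $\det(w,w')=1$. So $r'+y=r''+e$ with $r''\in X_{w'}$ and $e\in p(I\cap L)$. It follows that $y\in L$. Comparing the norms of $r'$ and $r''$ gives $y^2\in 2p\Z$, so the level divides $p$. If $r'+y$ has norm $2$ then $e$ is a multiple of $pe_{w'}$ and $r'+y\in X_{w'}$. Thus $X_w$ contains every norm $2$ vector of $L$ with first component $\sqrt p\,w$ and image in $\Delta_w$, and $x(X_w)$ is a union of $|\Delta_w|$ cosets of $pD^*$. Put $s=n-4$. The covolume of $pD^*$ is $p^{k+s/2}$, so that $|\Delta_w|=\delta p^{s/2}$. The number $1/\delta$ is a real average of finitely many $p$-th roots of unity and hence rational. This proves 2.

{\em The roots.} Let $W_1$ be generated by the reflections in the $X_w$. We claim that each $y\in L^*$ of norm $2$ is conjugate under $W_1$ to a vector with primitive $w(y)$. Since $y\notin pL^*$, one reflection achieves $w(y)\not\equiv 0$ modulo $p$. Then write $w(y)=\lambda w_0$ with $w_0$ primitive and choose $w'$ with $\det(w_0,w')=1$. For $r'\in X_{w'}$ the number $(y,r')$ is congruent modulo $\lambda$ to $(x(y),x(r'))$ plus a constant. Because $y^2=2$, no prime factor of $\lambda$ divides $x(y)$ in $D^*$. We can change $x(r')$ by $pD$ without changing the image of $r'$ in $\overline L$. So there are $r',r''\in X_{w'}$ with the same image such that $(y,r')\equiv 0$ and $(y,r'')\equiv 1$ modulo each prime factor of $\lambda$. Then $\sigma_{r''}\sigma_{r'}$ acts trivially on $\overline L$ and changes $w(y)$ into $\lambda w_0-tw'$ with $t$ prime to $\lambda$. This proves the claim.

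A root of class $1$ lies in $L^*$, so it is conjugate to an element of some $X_w$ and lies in $L$. Let $\Delta$ be the image of these roots, and let $y\in L$ have norm $2$ and the same image as the root $r$. We may assume that $w(y)$ is primitive. By the last step we can make $w(r)$ primitive without changing the image of $r$. The elements $\sigma_{r_1}\sigma_{r_1+pe_w}$ with $r_1\in X_w$ act trivially on $\overline L$ and generate $\Gamma(p)$ on $w$, up to sign if $p=2$. So we can arrange $w(r)=w(y)$, and then $y$ is a root. Finally if $r$ has class $d$ then $r/\sqrt d\in L^*$ has norm $2/d$, so that $d|p$. This proves 1.

{\em The dimension.} The theta function of $D$ lies in $M_k(\Gamma_0(p))$, which is spanned by two Eisenstein series. From its constant terms at the two cusps we find that $D$ has $8(2^{s/2}+1)$ vectors of norm $2$ if $p=2$, and $3(3^{s/2}-1)$ if $p=3$. No two of the cosets forming $x(X_w)$ differ by such a vector. If $s=0$ then $|\Delta_w|\leq 1$. If $s=2$ a vector of norm $2$ spans a line in $D/pD^*$, and each coset of this line contains at most one of our cosets. So $|\Delta_w|\leq p$. If $p=2$ and $s=4$ there are $40>24$ vectors of norm $2$. Hence they contain a root system $A_2$, and in the same way $|\Delta_w|\leq 4$. In each case $\delta\leq 1$. So $s\geq 6$ for $p=2$ and $s\geq 4$ for $p=3$. \qd

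We use the classification of the irreducible groups generated by a conjugacy class $\Delta$ of reflections in a nondegenerate quadratic space of dimension $n\geq 10$ over $\F_p$ (\cite{M} for $p=2$, \cite{W} and \cite{ZS} for $p=3$). Either $\Delta$ consists of all vectors of its norm, or it is the set of transpositions of a symmetric group of degree $n+1$ or $n+2$ in its natural module, or $p=3$ and it is the root system $D_n$.

\begin{prop}\label{split}
If all Leech planes of $F$ have shape $p^{24/p}$ then one of them is split.
\end{prop}
\pf Suppose not, and take $I$ and $L$ as above. Let $I'$ be another Leech plane, with lattice $L'$. If the roots spanning $L'$ had class $p$ we would have $(L,L')\subset\sqrt p\,\Z$. Choose $n$ vectors in $L$ and $n'$ vectors in $L'$ with Gram determinants prime to $p$. The Gram matrix of all of them is block diagonal modulo $\sqrt p$ and so is nonsingular. This contradicts $n+n'>2k+4=\dim V$. So the class is $1$, and $L'=L$ by Proposition \ref{mod}.

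Every isotropic vector lies in a Leech plane. Hence every primitive isotropic vector of $L$ has nonzero image in $\overline L$. A nonzero isotropic element of $L^*/L$ would lift to an isotropic vector $y$ with $py$ primitive in $L$, because $L$ splits a hyperbolic plane. So $L^*/L$ is anisotropic and has dimension at most $2$. Thus $n\in\{14,16\}$ if $p=2$ and $n\in\{10,12\}$ if $p=3$.

Next we show that $\Delta$ is connected under nonorthogonality. Its components span nondegenerate orthogonal subspaces. If these were all anisotropic $\Delta$ would have at most $24$ elements, which is less than $|\Delta_w|$. So one of them contains a nonzero isotropic vector. The Eichler transformations of $L$ are transitive on such vectors, so it lifts to a primitive isotropic vector, which is an $e_w$ for some Leech plane. The sets $X_{w'}$ with $\det(w,w')\not\equiv 0$ modulo $p$ are not orthogonal to $e_w$ and lie in our component. So do the remaining $X_{w'}$, because $\delta>1$. Since they span $L$, the set $\Delta$ is connected and the reflections generate an irreducible group.

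If $\Delta$ contained all vectors of its norm, a norm $2$ vector of $D$ would be a root orthogonal to $I$. So we are in one of the other cases. For $p=3$ this gives $|\Delta|\leq 2n(n-1)$, whereas $|\Delta|\geq 8|\Delta_w|>8\cdot 3^{n/2-2}$. For $p=2$ a linear form is nonzero on at most $(n+2)^2/4$ transpositions, whereas $e_w$ pairs nontrivially with at least $2|\Delta_w|>2^{n/2-1}$ elements of $\Delta$. Both are impossible for our values of $n$. \qd

\subsection{The simple roots of higher level}

\begin{prop}\label{high}
Suppose that $F$ has a Leech plane of shape $1^82^{-8}4^8$ or $1^42^24^4$, or a split plane of shape $2^{12}$ or $3^8$. Then $F$ is equivalent to the corresponding $\Phi_g$.
\end{prop}
\pf We have (\ref{nf}) with $\omega=p$, where $p=3$ for $3^8$ and $p=2$ otherwise. The function $\Phi_g$ satisfies the same hypothesis. By Propositions \ref{weyl} and \ref{cand} it suffices to show that the centres of the simple roots are unique up to an isometry of $E$.

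Call $y$ a {\em candidate} of level $m$ if it satisfies the conditions of Proposition \ref{cand}. Two candidates are {\em compatible} if $(y-y')^2\geq 2/m+2/m'$. Distinct simple roots are compatible. Conversely a candidate that is compatible with all other centres is itself a centre, since otherwise it would lie in none of the balls.

Let $p=2$. The lattice $\La^*=\frac12\La'$ has minimum at least $1$, so candidates of level $4$ are compatible. Candidates of levels $2$ and $4$ have $(y-y')^2\in\frac12+\Z$ and are compatible too. So all candidates of level $4$ are centres, and only level $2$ has to be considered. For $k=4$ there are no candidates, as $E_8(2)$ has covering radius $\sqrt2$. For $k=5$ the candidates of level $2$ are vectors of odd norm in $\Z^{10}$. They are compatible and hence all are centres. This settles the first two shapes.

Now let $f=\eta(p\tau)^{24/p}$. The three pairs among $w,w',w+w'$ are split, so $\La=\La'=p\La^*$. Thus $\La(1/p)$ is unimodular. As $\La$ is even with minimum at least $4$, it is $D_{12}^+(2)$ or $E_8(3)$. For $p=3$ the norms in $\La^*$ exclude level $9$. We write the Fourier-Jacobi coefficient of index $p$ as
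\[ c\sum_{\ell\in\La}b(\ell)\,q^{\ell^2/2p}\,e((\ell,\zz)) \]
and define $b'$ in the same way at $u'$. Since $b'$ is supported on $\La$, the function $b$ has period $p\La$, and Poisson summation gives
\begin{equation}\label{php}
b'(\ell')=p^{-k}\sum_{\ell\in\La/p\La}b(\ell)\,e(-(\ell,\ell')/p^2).
\end{equation}
The coefficient of $q^p$ in $f$ is zero. So the exponents of level $p$ are the $\sigma_\bt\rho$ with $\bt$ simple of level $p$, and the $\sigma_\al\sigma_{\al'}\rho$ where $\al,\al'$ have level $1$ and their centres differ by a minimal vector of $\La$. Hence $b=1_P-1_\Sigma$. Here $P\subset\La/p\La$ consists of the classes of minimal vectors, and $\Sigma$, which is disjoint from $P$, consists of the classes $py$ of the centres of level $p$. Likewise $b'=1_P-1_{\Sigma'}$. Putting $\ell'=0$ gives $|\Sigma|=|P|$. This number is $132$ for $p=2$ and $240$ for $p=3$.

{\em The shape $2^{12}$.} In the usual coordinates of $D_{12}^+$ a candidate of level $2$ has six coordinates in $\frac12+\Z$ and six in $\Z$. The first six positions form its hexad. Each hexad carries two classes modulo $D_{12}$, and the centres fill $264$ such classes. Two classes whose hexads share five points have representatives at squared distance $1$ in $E$, which are not compatible. So there are at most $\binom{12}{5}/6=132$ hexads. Hence they form a Steiner system $S(5,6,12)$ and both classes occur for each hexad. This system is unique up to a permutation of the coordinates.

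{\em The shape $3^8$.} We identify $\La/3\La$ with $E_8/3E_8$ and use its form modulo $3$. Then $P$ is the image of the roots of $E_8$, and $\Sigma$ lies in the $1920$ other classes of norm $2$, which correspond to the shallow holes.

We first show that $\Sigma=\Sigma'$ and that $\Sigma$ is closed under its own reflections. Let $\bt$ be $\sqrt3$ times a root, with $x(\bt)\in\La\setminus3\La$ and $v(\bt)=3(iu+ju')$, $i,j\in\Z$. If $i=\pm1$ then $(\bt,r')/3$ takes all integer values on $X_{u'}$. So a reflection changes $j$ arbitrarily while fixing $x(\bt)$ modulo $3\La$. The same holds with $i$ and $j$ exchanged. If $v(\bt)=3u$ then $\bt$ has level $3$ and norm $6$, so it is simple. This gives $\Sigma=\Sigma'$. If $\gamma,\gamma'\in\Sigma$ have product $\mp1$, we represent them by simple roots $\bt$ at $u$ and $\bt'$ at $u'$. Changing $t$ we can arrange $(\bt,\bt')=\mp3$. Then $\bt\pm\bt'$ is again of the above form, so that $\gamma\pm\gamma'\in\Sigma$.

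Now take $\ell'\in\Sigma$ in (\ref{php}). It is orthogonal to $72$ elements of $P$, which form a system $A_8$. So the sum over $P$ is $-12$, and the sum over $\Sigma$ is $69$. This means that $\ell'$ is orthogonal to exactly $126$ elements of $\Sigma$.

Each of the $135$ deep holes of $\La$ has $128$ shallow holes at squared distance $2/3$, and each shallow hole has $9$ deep holes at this distance. Compatible shallow holes make angles of at least $\pi/2$ at a deep hole, so there are at most $16$ centres around it. Since $240\cdot 9=135\cdot 16$ there are always $16$, and they form a cross-polytope. Writing the deep hole as $o$ and the centres as $o+h/3$, their classes are $-2h$. So $\Sigma$ contains an orthogonal basis $\gamma_1,\ldots,\gamma_8$.

The set $\Sigma$ is invariant under sign changes in this basis, and its elements have weight $1$, $4$ or $7$. Apart from $\pm\gamma_i$ there are $112$ elements not orthogonal to $\gamma_i$. This excludes weight $7$, which would give $128$. So the supports of weight $4$ are $14$ tetrads, and each point lies in $7$ of them. Two tetrads meeting in one point would give an element of weight $7$. If two met in three points, all five tetrads in their union would occur. Any other tetrad would then meet the union in three points, and the three remaining points would need $21$ tetrads. So the tetrads form the Steiner system $S(3,4,8)$. The set $P$ has the same description. Hence $\Sigma=\iota(P)$ for an isometry $\iota$ of $E_8/3E_8$.

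The lattice $E_8^3$ with its cyclic permutation $g$ is obtained by gluing $\La$ to $A=A_2\otimes E_8$ along $E_8/3E_8$. Nonzero vectors of $\La^*$ and $A^*$ have norms at least $2/3$ and $4/3$. In both cases equality occurs exactly in the classes $P$. We twist the gluing by $\iota$. Since $P\cap\Sigma$ is empty we obtain an even unimodular lattice without roots, i.e. the Leech lattice. As $g$ acts trivially on $A^*/A$ it extends to an automorphism of shape $3^8$. The vectors with a component of norm $4/3$ in $A^*$ form orbits at squared distance $4$. So the centres of level $3$ of $\Phi_g$ are given by $\Sigma$. \qd

\section{The classification}

In this section we construct the new product and put the results together.

\subsection{A new product in dimension 10}

Let $M=\Z^{12}$ with the form $\mbox{diag}(1^{10},-1,-1)$, and let $K$ be the sublattice defined by $\al_{2i-1}\equiv\al_{2i}$ modulo $2$ for $i=1,\ldots,6$. Then $K\cong M(2)$ and $K^*=\frac12K$. The denominator function of the fake monster superalgebra is an expansion of a form $\Psi_M$ of weight $4$ with simple zeros exactly on the $\al^\perp$, where $\al\in M$ and $\al^2=1$ (\cite{B4}, Example 13.7, and \cite{S1}). The lattice $K$ gives a second copy $\Psi_K$ on the same domain, with zeros $\bt^\perp$ for $\bt\in K$ and $\bt^2=2$.

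For $\al\in M$ and $\bt\in K$ define $x,y\in\F_2^6$ by $x_i=\al_{2i-1}+\al_{2i}$ and $y_i=\bt_{2i}$. Modulo $2$ we have $\al^2\equiv\sum x_i$, $\bt^2/2\equiv\sum y_i$ and $(\al,\bt)\equiv x\cdot y$. Put
\begin{align*}
\varepsilon(\al)&=(-1)^{x_6+(x_1+x_6)(x_2+x_6)+(x_3+x_6)(x_4+x_6)},\\
\varepsilon'(\bt)&=(-1)^{y_5+(y_1+y_5)(y_2+y_5)+(y_3+y_5)(y_4+y_5)}
\end{align*}
if $\sum x_i$, resp. $\sum y_i$, is odd, and zero otherwise. Substituting $x_i+x_6$ for $x_i$, $i\leq 4$, we find
\begin{equation}\label{bent}
\sum_{\al\in M/K}\varepsilon(\al)(-1)^{(\al,\bt)}=8\,\varepsilon'(\bt).
\end{equation}

\begin{prop}\label{new}
There is a singular product $\Psi$ with $l=10$ whose zeros are the $\al^\perp$ with $\al\in M$, $\al^2=1$, $\varepsilon(\al)=1$ and the $\bt^\perp$ with $\bt\in K$, $\bt^2=2$, $\varepsilon'(\bt)=1$.
\end{prop}
\pf Consider the vector $b=\sum_{\al\in M/K}\varepsilon(\al){\mathfrak e}_\al$ in the Weil representation $\varrho$ of $K$. The generator $T$ of $SL_2(\Z)$ multiplies it by $-1$. By (\ref{bent}) we have
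\[ \varrho(S)^{\pm1}b=\frac18\sum_{\bt\in K/2K}\varepsilon'(\bt)\,{\mathfrak e}_{\bt/2}, \]
and $T^2$ multiplies this vector by $-1$. So $\Gamma_0(2)$ acts on $b$ by the character of $h=\eta(\tau)^4\eta(2\tau)^4$, and
\[ H=\sum_{A\in\Gamma_0(2)\backslash SL_2(\Z)}(1/h)|A\;\varrho(A)^{-1}b \]
is a modular form of weight $-4$ for $\varrho$. We have $1/h=q^{-1/2}+O(q^{1/2})$ and $(1/h)|S=4q^{-1/4}+O(q^{1/4})$. Using the representatives $1,S,ST$ we get
\[ H=q^{-1/2}\sum_{\al\in M/K}\varepsilon(\al)\,{\mathfrak e}_\al+q^{-1/4}\sum_{\bt^2\equiv2\ (8)}\varepsilon'(\bt)\,{\mathfrak e}_{\bt/2}+O(q^{1/4}). \]
By \cite{B4}, Theorem 13.3, the Borcherds product $\Psi_0$ of $H$ has weight $0$, order $\varepsilon(\al)$ along the zeros of $\Psi_M$, order $\varepsilon'(\bt)$ along those of $\Psi_K$, and no other zeros or poles. So $\Psi_0\Psi_M\Psi_K$ is holomorphic of weight $8$ with double zeros on the stated divisors. Let $\Psi$ be its square root. \qd

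\subsection{The main theorems}

\begin{thm}\label{main}
Let $F$ be a singular product on $O_{l,2}$ with $l\geq 9$. Then either $F$ is equivalent to exactly one of the nine functions $\Phi_g$ with the shapes
\[ \renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
l=26&l=18&l=14&l=12&l=10\\ \hline
1^{24}&1^82^8&1^63^6,\ 2^{12}&1^42^24^4&1^82^{-8}4^8,\ 3^8,\ 1^45^4,\ 1^22^23^26^2
\end{array}\]
or $l=10$ and every Leech plane of $F$ has shape $2^44^4$. In particular there are exactly five singular products with $l\geq 11$ up to equivalence, and all are twisted denominator functions of the fake monster algebra.
\end{thm}
\pf By Propositions \ref{shapes}, \ref{sqf} and \ref{high} we may assume that each Leech plane has shape $2^44^4$ or is a nonsplit plane of shape $2^{12}$ or $3^8$. A plane of shape $2^44^4$ has $(1,0)$ and $(0,2\sqrt2)$ in $U$ and so gives roots of relative class $2$. By Proposition \ref{mod} it cannot occur together with a nonsplit plane of shape $3^8$. So all planes have the same shape, and by Proposition \ref{split} this is $2^44^4$.

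The products of equal dimension in the table differ in the relative classes of their roots. In the order of the table these are $\{1,3\}$, $\{1,2\}$ for $l=14$ and $\{1\}$, $\{1,3\}$, $\{1,5\}$, $\{1,2,3,6\}$ for $l=10$. \qd

\begin{thm}\label{super}
Let $F$ be a singular product with $l\geq 9$, and suppose that there is a 0 dimensional cusp at which $F$ has no real roots, i.e. a rational isotropic vector orthogonal to no root. Then $l=10$ and $F$ is equivalent to the denominator function of the fake monster superalgebra.
\end{thm}
\pf By Proposition \ref{weyl} the form $F$ does not vanish at this cusp. So for a Leech plane through it $f$ is not a cusp form. The only such shape in Proposition \ref{shapes} is $1^82^{-8}4^8$, and it determines $F$ by Proposition \ref{high}. The denominator function of the fake monster superalgebra has constant term $1$ and so satisfies the hypothesis. \qd

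\begin{thm}
The singular product $\Psi$ of Proposition \ref{new} is not equivalent to $\Phi_g$ for any $g\in Co_0$. Its Leech planes have shape $2^44^4$.
\end{thm}
\pf The roots of $\Psi$ are vectors $\sqrt2\,\al$ and $\bt$, and both kinds occur. So their relative classes are $\{1,2\}$, and the second statement follows from Theorem \ref{main}. Moreover any two roots of the same class have even product.

The group $Co_0$ has six classes with fixed lattice of rank $8$ (\cite{Ko}). Four are in Theorem \ref{main}, and $1^{-8}2^{16}$ is covered by Theorem \ref{super}. The last one contains an element $g\in M_{24}$ of cycle type $2^44^4$. We show that $\Phi_g$ has two roots of the same class with odd product.

Choose a $4$-cycle $B$ of $g$ and a point $a$ in a $2$-cycle. The octad $O$ containing $B$ and $a$ is fixed by $g^2$. If it were fixed by $g$, then $g$ would act on it with cycle type $2^24$. This is impossible, because the stabilizer of an octad induces only even permutations. So $O\cap gO=B$. In the usual coordinates of the Leech lattice let $\sqrt8\,x$ have entry $-3$ at $a$ and $1$ elsewhere, and let $\sqrt8\,x'$ have entry $2$ on $O$ and $0$ elsewhere. Both vectors have $g$-orbits of length $2$ at squared distance $4$. They give simple roots $\bt,\bt'$ of level $2$ with
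\[ (\bt,\bt')/2=4-x^2-x'^2+(x,x')+(x,gx')=4-4-4+1+2=-1. \]
So the roots $\bt/\sqrt2$ and $\bt'/\sqrt2$ have the same class and odd product. \qd

\end{document}
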